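# Sharp fourth-order trace inequalities that control the total scalar curvature of the boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen the sharp trace inequalities of Ache and Chang in every dimension $d\ge4$. The energy, the constant and the extremals are unchanged, but the boundary volume is replaced by the total scalar curvature of the boundary, which contains a gradient term. The proof rests on two results of independent interest: the sharp product law for Sobolev spaces on the sphere, and sharp inequalities between conformally invariant energies of different orders.

## 1. Introduction

Let $B\subset\mathbb R^d$ be the unit ball and $n=d-1$. Let $d\sigma$ be surface measure on $S^n=\partial B$, and put $d\xi=d\sigma/|S^n|$. Functions on $B$ and $S^n$ are real-valued. For $v\in C^\infty(\overline B)$ with trace $f$, set
$$
\mathcal E(v)=\int_B(\Delta v)^2dx+\oint_{S^n}\big(2|\nabla f|^2+b_df^2\big)d\sigma,\qquad b_d=\frac{d(d-4)}2,\quad c_d=\frac{d(d-2)(d-4)}4 .
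$$

### Previous results

Ache and Chang [1, Theorems A and B] proved that, under the boundary condition
$$
\partial_\nu v=-\tfrac{d-4}{2}f, \tag{N}
$$
one has
$$
c_d|S^n|\Big(\int|f|^{\frac{2(d-1)}{d-4}}d\xi\Big)^{\frac{d-4}{d-1}}\le\mathcal E(v)\qquad(d\ge5), \tag{A}
$$
$$
\log\int e^{3(f-\bar f)}d\xi\le\frac3{16\pi^2}\mathcal E(v)\qquad\Big(d=4,\ \bar f=\int f\,d\xi\Big). \tag{B}
$$
(The arXiv statement of Theorem A has a misprinted denominator in (N) and in the exponent of the extremals; compare [8].)

Later work goes in three directions.

* **Other boundary data and orders.** Case [5] removed (N). Higher-order versions are in [13, 21, 22]. As in (A) and (B), the boundary data are measured by Lebesgue norms or exponential integrals.
* **Remainders and constraints.** The stability theorem of Chen–Frank–Weth [7] yields a remainder in (A) with a non-explicit constant. Chen–Wei–Wu [8] improved the leading constants under moment constraints. Under a centre-of-mass constraint, Gui–Li–Wei–Ye [14] found the sharp form of the inequality underlying (B), and Li [18] that of the second-order trace inequality.
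* **Comparison of curvature integrals.** For conformal metrics on $S^n$, $n\ge5$, with positive scalar curvature, Ge–Wang–Wei [12] bounded the total fourth-order $Q$-curvature below by the total scalar curvature, with the sharp constant. Frank–Ge–Wang–Wei [10] removed the sign condition. Conjecture 1 of [12] asks for the analogue for all even orders $0<2l<2k<n$, under a positivity assumption. The case $(l,k)=(1,3)$ is announced there. These results do not treat the nonlocal third-order operator that governs $\mathcal E$.

### New results

**Theorem 1.** *Let $v\in C^\infty(\overline B)$ satisfy* (N). *If $d\ge5$, then*
$$
c_d|S^n|\left(\int|f|^{\frac2{d-4}}\Big(f^2+\frac{4(d-3)}{(d-1)(d-4)^2}|\nabla f|^2\Big)d\xi\right)^{\frac{d-4}{d-3}}\le\mathcal E(v). \tag{A$'$}
$$
*If $d=4$, then*
$$
3\log\int e^{f-\bar f}\Big(1+\frac13|\nabla f|^2\Big)d\xi\le\frac3{16\pi^2}\mathcal E(v). \tag{B$'$}
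$$
*Equality holds if and only if $v$ is biharmonic and, for some $c\in\mathbb R$ and $z\in B$,*
$$
f=c(1-z\cdot\xi)^{-\frac{d-4}2}\quad(d\ge5),\qquad f=c-\log(1-z\cdot\xi)\quad(d=4).
$$

Apply the sharp first-order Sobolev inequality on $S^n$ to $|f|^{(d-3)/(d-4)}$, or to $e^{f/2}$. It shows that the left sides of (A′) and (B′) are **strictly larger** than those of (A) and (B), unless $f$ is one of the extremals. The gain is unbounded: for $f=2+\sin(N\xi_1)$, the new left sides tend to infinity with $N$ and the old ones stay bounded.

The integrals in (A′) and (B′) are the normalized total scalar curvatures of $f^{4/(d-4)}g_{S^n}$ (for $f>0$) and $e^{2f}g_{S^3}$. No sign, curvature or moment condition is imposed.

Theorem 1 follows from general results on the sphere. For $-n<s<n$, let $A_s$ act on spherical harmonics of degree $k$ by
$$
p_s(k)=\prod_{j=0}^{k-1}\frac{n+2j+s}{n+2j-s}.
$$
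Thus $A_s=P_s/P_s(1)$, where $P_s$ is the fractional GJMS operator of order $s$, with eigenvalues $\Gamma(k+\frac{n+s}2)/\Gamma(k+\frac{n-s}2)$. This last formula also defines $P_n$, with $P_n1=0$. Put
$$
E_s(f)=\langle f,A_sf\rangle ,
$$
where the pairing is that of $L^2(d\xi)$. An *$s$-bubble with centre $z$* is a function $c(1-z\cdot\xi)^{-(n-s)/2}$ with $|z|<1$. We write $f^{[\beta]}=|f|^\beta\operatorname{sgn}f$.

**Theorem 2 (sharp product law).** *Let $n\ge1$, $s_1,s_2<n$ and $s_1+s_2>0$. For nonzero $f_1,f_2\in C^\infty(S^n)$,*
$$
E_{s_1+s_2-n}(f_1f_2)\le E_{s_1}(f_1)\,E_{s_2}(f_2).
$$
*Equality holds if and only if the $f_i$ are $s_i$-bubbles with a common centre.*

**Theorem 3.** *Let $f,w\in C^\infty(S^n)$. In* (i) *and* (ii), *let $-n<s<t<n$ and $\beta=\frac{n-s}{n-t}$.*

(i) *If $n\ge5$ and $0<s\le2$, then $E_s(f^{[\beta]})\le E_t(f)^\beta$.*

(ii) *If $\beta$ is an integer, then $E_s(f^\beta)\le E_t(f)^\beta$, for every $n\ge1$.*

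(iii) *For every $n\ge1$ and $-n<s<n$,*
$$
\frac1{n-s}\log E_s\big(e^{\frac{n-s}2w}\big)\le\int w\,d\xi+\frac{\langle w,P_nw\rangle}{2(n-1)!}.
$$

*Equality holds in* (i) *and* (ii) *exactly for $t$-bubbles, and in* (iii) *exactly for $w=c-\log(1-z\cdot\xi)$, $|z|<1$.*

The product law with an unspecified constant is classical [2], and bounds for related inhomogeneous constants are in [20]. If $s_1,s_2\ge0$ and $s_1+s_2\le n$, Theorem 2 follows from Hölder's inequality and Lieb's theorem. To my knowledge the sharp form is new in the remaining range, which is the one we need.

Part (i) contains the sphere inequality of [10] as the case $(s,t)=(2,4)$, with a different proof. It also proves Conjecture 1 of [12] for $l=1$ and every $k$, without the positivity assumption. Part (ii) does the same whenever $n-2k$ divides $n-2l$. We do not settle the other cases of that conjecture. Part (iii) is Beckner's inequality [3] when $s=0$, and strengthens it when $s>0$. We neither use nor recover the constrained inequalities of [8, 14, 18].

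## 2. Standard facts

Let $H_s=H^{s/2}(S^n)$, with norm $\|f\|_s=E_s(f)^{1/2}$. Its dual is $H_{-s}$, since $A_{-s}=A_s^{-1}$. Multiplication by a smooth function is bounded on $H_s$, and $H_s\subset H_{s'}$ compactly if $s>s'$. For (F1)–(F4) see [3, 4, 11, 15, 19].

**(F1)** For a Möbius transformation $\Phi$ of $S^n$ with Jacobian $J_\Phi>0$, put $\pi_s(\Phi)f=J_\Phi^{(n-s)/2n}f\circ\Phi$. Then $A_s\pi_s(\Phi)=\pi_{-s}(\Phi)A_s$, so $\pi_s(\Phi)$ is unitary on $H_s$. The $s$-bubbles are exactly the images of the constants.

**(F2)** Let $\mathcal S:\mathbb R^n\to S^n\setminus\{p\}$ be inverse stereographic projection. The map $f\mapsto u=J_{\mathcal S}^{(n-s)/2n}f\circ\mathcal S$ extends to a constant multiple of a unitary map from $H_s$ onto $\dot H^{s/2}(\mathbb R^n)$. The latter space has squared norm $\int|\omega|^s|\hat u|^2d\omega$, and $C_c^\infty(\mathbb R^n)$ is dense in it.

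**(F3)** (Lieb.) For $0<s<n$,
$$
\|f\|_{L^{2n/(n-s)}(d\xi)}^2\le E_s(f),\qquad E_{-s}(f)\le\|f\|^2_{L^{2n/(n+s)}(d\xi)},
$$
with equality only for bubbles.

**(F4)** For $-n<s<0$, the operator $A_s$ has kernel $C|\xi-\eta|^{-n-s}$ with $C>0$. For $0<s<2$, there is $C>0$ with
$$
\langle u,(A_s-1)v\rangle=C\iint\frac{(u(\xi)-u(\eta))(v(\xi)-v(\eta))}{|\xi-\eta|^{n+s}}\,d\xi\,d\eta .
$$

**(F5)** (Douady–Earle [9].) Every nonzero finite positive measure on $S^n$ without atoms has a conformal barycentre in the open unit ball. This assignment commutes with Möbius transformations of the ball.

## 3. Proof of Theorem 2

Passing to the modulus of the Fourier transform and then recovering the phase is an idea used by Lenzmann and Sok [17]. We apply it in every stereographic chart, in the spirit of Lieb's use of conformal symmetry [19].

Put $s_3=n-s_1-s_2$. Then $|s_i|<n$ for all $i$, and $s_i+s_j>0$ for $i\ne j$. The form
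$$
T(f_1,f_2,f_3)=\int f_1f_2f_3\,d\xi
$$
is invariant under $f_i\mapsto\pi_{s_i}(\Phi)f_i$, because $\sum_i(n-s_i)=2n$. We show that its norm $M$ on $H_{s_1}\times H_{s_2}\times H_{s_3}$ equals $1$, and we find all maximizers.

**Step 1: boundedness.** Fix a pole $p$ and let $u_i$ correspond to $f_i$ as in (F2). Let $\phi_i$ be the positive multiple of $|\omega|^{s_i/2}\hat u_i$ with $\|\phi_i\|_{L^2}=\|f_i\|_{s_i}$. Every $\phi\in L^2$ with $\phi(-\omega)=\overline{\phi(\omega)}$ arises in this way. For $u_i\in C_c^\infty(\mathbb R^n)$,
$$
T(f_1,f_2,f_3)=C\iint\prod_{i=1}^3|\omega_i|^{-s_i/2}\phi_i(\omega_i)\,d\omega_1d\omega_2,\qquad\omega_3=-\omega_1-\omega_2, \tag{1}
$$
with $C>0$. Define
$$
[\phi_i]=\sup_{R>0}R^{-\frac{n-s_i}2}\int_{|\omega|\le R}|\omega|^{-s_i/2}|\phi_i|\,d\omega .
$$
Since $s_i<n$, Cauchy–Schwarz gives $[\phi_i]\le C\|\phi_i\|_{L^2}$.

Consider the region where $|\omega_1|$ is the smallest of the three lengths and $2^j\le|\omega_2|<2^{j+1}$. There $2^{j-1}\le|\omega_3|\le2^{j+2}$, so
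$$
|\omega_2|^{-s_2/2}|\omega_3|^{-s_3/2}\le C2^{-j(n-s_1)/2}.
$$
Apply Cauchy–Schwarz in $\omega_2$, then integrate over $|\omega_1|\le2^{j+1}$. The absolute integral over this region is at most
$$
C[\phi_1]\,\|\phi_2\|_{L^2(2^j\le|\omega|<2^{j+1})}\|\phi_3\|_{L^2(2^{j-1}\le|\omega|\le2^{j+2})}.
$$
Sum over $j$ and permute the indices. The integral in (1) converges absolutely for all $\phi_i\in L^2$, and it is bounded by
$$
C\sum_i[\phi_i]\prod_{l\ne i}\|\phi_l\|_{L^2}. \tag{2}
$$

So $T$ is bounded on smooth triples that vanish near a common point. Write $1=\chi_1^3+\chi_2^3$, where each $\chi_l$ is smooth and vanishes near some point. This shows that $T$ is bounded on all smooth triples. By density, its continuous extension satisfies (1) for every pole $p$.

**Step 2: a maximizer exists.** Take a maximizing sequence $(f_1^j,f_2^j,f_3^j)$ of unit vectors. By (1), we may replace each $\phi_i^j$ by $|\phi_i^j|$. By (2), after relabelling and passing to a subsequence, $[\phi_1^j]>c>0$. The integral (1) is invariant under simultaneous $L^2$-normalized dilations, so we may assume
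$$
\int_{|\omega|\le1}|\omega|^{-s_1/2}\phi_1^j\,d\omega\ge c .
$$
Along a subsequence, $f_i^j=f_i+g_i^j$ with $g_i^j\rightharpoonup0$, and $f_1\neq0$.

Expand $T(f_1^j,f_2^j,f_3^j)$. Terms with exactly one factor $g_i^j$ tend to zero by weak convergence. Terms with exactly two such factors also tend to zero. Indeed, if $\chi$ is smooth, then $\chi g_2^j\to0$ strongly in $H_{-s_3}$ because $s_2>-s_3$, and so $T(\chi,g_2^j,g_3^j)\to0$. This extends to all $\chi\in H_{s_1}$ by density, and the other two terms are treated in the same way.

With $\alpha_i=\|f_i\|_{s_i}$, Hölder's inequality now gives
$$
M\le T(f_1,f_2,f_3)+M\prod_i\sqrt{1-\alpha_i^2}\le M\Big(\prod_i\alpha_i+\prod_i\sqrt{1-\alpha_i^2}\Big)\le M\prod_i\big(\alpha_i^3+(1-\alpha_i^2)^{3/2}\big)^{1/3}.
$$
Hence each $\alpha_i$ is $0$ or $1$. Since $\alpha_1\ne0$, the middle expression forces all $\alpha_i=1$. Thus $T(f_1,f_2,f_3)=M$.

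**Step 3: every maximizer is symmetric in every chart.** Let $(f_i)$ be any triple of unit vectors with $T(f_1,f_2,f_3)=M$, and fix any pole $p$. Put $a_i=|\hat u_i|$. These functions are even.

By (1), $(|\phi_i|)$ is also a maximizer. Viewing (1) as a linear functional of its first argument, we see that $|\phi_1|$ is a positive multiple of $|\omega|^{-s_1/2}(a_2*a_3)$. The same holds for the other indices.

Let $\Omega_1=\{a_2*a_3>0\}$, and define $\Omega_2,\Omega_3$ cyclically. Up to a null set, $\Omega_i=\{a_i>0\}$. A convolution of nonnegative measurable functions is an increasing limit of continuous functions, so each $\Omega_i$ is open. Each is also nonempty and symmetric. It follows that $\Omega_1\supset\Omega_2+\Omega_3$, and cyclically. Hence
$$
\Omega_1\supset\Omega_1+(\Omega_2+\Omega_2).
$$
The set $\Omega_2+\Omega_2$ contains a ball about $0$, so $\Omega_1=\mathbb R^n$. Likewise $\Omega_2=\Omega_3=\mathbb R^n$.

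The phases $e_i=\hat u_i/a_i$ are therefore defined almost everywhere, and $e_i(-\omega)=\overline{e_i(\omega)}$. Taking absolute values does not increase (1), so
$$
e_1(\omega)e_2(\omega')=e_3(\omega+\omega')\quad\text{for a.e. }(\omega,\omega').
$$
Integrate in $\omega'$ against a test function $\chi$ with $\int\chi e_2\ne0$. This shows that $e_1$ has a continuous representative. So does $e_2$, and hence so does $e_3$. The identity then holds everywhere. Consequently the functions $e_i/e_i(0)$ all equal one continuous character $e^{-ix_0\cdot\omega}$.

Since the $a_i$ are even, all three $u_i$ are invariant under $x\mapsto2x_0-x$. On the sphere this map is a Möbius transformation $\iota_p$ satisfying
$$
\iota_p(p)=p,\qquad d\iota_p|_p=-\mathrm{Id},\qquad\pi_{s_i}(\iota_p)f_i=f_i\quad(i=1,2,3). \tag{3}
$$

**Step 4: classification.** Since $\sum s_i=n$, some $s_l$ is positive. By (F3), the measure $|f_l|^{2n/(n-s_l)}d\xi$ is finite. By (F5), after applying one Möbius transformation to the maximizer, we may assume that its barycentre is $0$.

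By (3), every $\iota_p$ preserves this measure. So $\iota_p$ fixes $0$ and is orthogonal, and (3) gives
$$
\iota_p(\xi)=2(p\cdot\xi)p-\xi .
$$
The products $\iota_p\iota_q$ are the products of two hyperplane reflections, and these generate $SO(n+1)$. Thus each $f_i$ is rotation invariant, hence constant. Therefore $M=1$, and the maximizers are bubbles with a common centre.

Finally, take $f_3=A_{-s_3}(f_1f_2)$. Then $T(f_1,f_2,f_3)=E_{s_3}(f_3)=E_{-s_3}(f_1f_2)$, which gives the inequality of Theorem 2 and the necessity of the equality condition. Sufficiency follows from (F1). ∎

## 4. Proof of Theorem 3(ii) and (iii)

**(ii)** Put $t_j=n-j(n-t)$, so that $t_1=t$ and $t_\beta=s$. For $1\le j<\beta$ we have $t_j+t=n+t_{j+1}>0$, and Theorem 2 gives
$$
E_{t_{j+1}}(f^{j+1})\le E_{t_j}(f^j)E_t(f).
$$
Iterating proves (ii). For $f\ne0$, equality forces equality at $j=1$, so $f$ is a bubble. Bubbles give equality at every step.

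**(iii)** For $0<a<n$ put $L(a)=\frac1{2a}\log E_{n-2a}(e^{aw})$. Theorem 2 gives $L(a)\le L(a/2)$, with equality exactly when $w=c-\log(1-z\cdot\xi)$.

For $k\ge1$,
$$
a\,p_{n-2a}(k)=a\prod_{j=0}^{k-1}\frac{n-a+j}{a+j}\ \uparrow\ \frac{(n+k-1)!}{(n-1)!\,(k-1)!}\qquad\text{as }a\downarrow0 .
$$
The limit is the eigenvalue of $P_n/(n-1)!$. Also $(e^{aw}-1)/a\to w$ in $C^\infty$. Separating the degree-zero term, we get
$$
E_{n-2a}(e^{aw})=1+a\Big(2\int w\,d\xi+\frac{\langle w,P_nw\rangle}{(n-1)!}\Big)+o(a).
$$
Hence $L(a)\le L(a/2)\le L(a/4)\le\cdots$ converges to the right side of (iii). Taking $a=(n-s)/2$ gives (iii) and its equality cases. ∎

## 5. Proof of Theorem 3(i)

In this section $n\ge5$. We use the variations $(1+\varepsilon\xi_i)f$ of Frank and Lieb [11] (see also Case [6]), after a normalization going back to Hersch [16]. Here the second variation alone does not force $f$ to be constant. We combine it with a Cauchy–Schwarz estimate linking the three orders $2s-t$, $s$ and $t$.

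For $-n<s\le2$ and $\max(s,0)<t<n$, let $I(s,t)$ be the statement
$$
E_s\big(f^{[(n-s)/(n-t)]}\big)\le E_t(f)^{(n-s)/(n-t)}\qquad\text{for all }f\in C^\infty(S^n).
$$
We record three observations.

* $I(s,t)$ extends to all $f\in H_t$. If smooth $f_j\to f$ in $H_t$, then the powers converge in $L^1$ by (F3), and Fatou's lemma applies to the spherical harmonic expansion of $E_s$.
* Consequently, for $0<s\le2$, the statements $I(r,s)$ and $I(s,t)$ imply $I(r,t)$.
* $I(s,t)$ holds when $s\le0$, by (F3).

### 5.1 Two lemmas

Write $\lambda=\lambda_k=k(k+n-1)$ for the eigenvalues of $-\Delta$ on $S^n$. For $0<s<n$ put
$$
\gamma_s=\frac{(n-s)(n+s-2)}4=\frac{(n-1)^2-(s-1)^2}4,\qquad y_s=\frac{\lambda}{\lambda+\gamma_s}.
$$
The product formula for $p_s$ telescopes to
$$
p_s=(1+\lambda/\gamma_s)\,p_{s-2}. \tag{4}
$$
So $D_s=A_s-A_{s-2}$ has eigenvalues $p_sy_s$. Put $F_s(u)=\langle u,D_su\rangle$. Then $0\le F_s\le E_s$, and $F_s(u)=0$ only when $u$ is constant.

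The first lemma is the commutator identity behind [6, 11].

**Lemma 4.** *For $0<s<n$ and $u\in H_s$,*
$$
\sum_{i=1}^{n+1}E_s(\xi_iu)=\frac{(n+s)E_s(u)-2sF_s(u)}{n-s}.
$$

*Proof.* Let $Y$ be a homogeneous harmonic polynomial of degree $k$, and put $b=2k+n-1$. On the sphere, $\xi_iY$ has components only in degrees $k\pm1$, and the lower one is $\partial_iY/b$. Since $\sum\xi_i\partial_iY=kY$, the operator $\sum\xi_iA_s\xi_i$ multiplies $Y$ by
$$
p_s(k)\Big[\frac{k+n-1}b\cdot\frac{b+1+s}{b+1-s}+\frac kb\cdot\frac{b-1-s}{b-1+s}\Big]=p_s(k)\Big[1+\frac{2s(n+s-2)}{b^2-(s-1)^2}\Big].
$$
As $b^2-(s-1)^2=4(\lambda+\gamma_s)$, the last bracket equals $1+\frac{2s}{n-s}(1-y_s)$. ∎

The second lemma is a form of the Stroock–Varopoulos inequality.

**Lemma 5.** *Let $0<s\le2$, $\beta>1$ and $\theta=\beta^2/(2\beta-1)$. If $K=A_s-1$ or $K=D_s$, then for smooth $f$,*
$$
\langle f^{[\beta]},Kf^{[\beta]}\rangle\le\theta\,\langle f^{[2\beta-1]},Kf\rangle .
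$$

*Proof.* All the functions involved are $C^1$. If $s=2$, both operators equal $-\Delta/\gamma_2$, and the chain rule gives equality.

If $s<2$, write $D_s=(A_s-1)+(1-A_{s-2})$ and recall that $A_{s-2}1=1$. By (F4), for either choice of $K$, the form $\langle u,Kv\rangle$ is the integral of $(u(\xi)-u(\eta))(v(\xi)-v(\eta))$ against a nonnegative kernel. It remains to use
$$
(x^{[\beta]}-y^{[\beta]})^2=\Big(\beta\int_y^x|\tau|^{\beta-1}d\tau\Big)^2\le\theta\,(x-y)(x^{[2\beta-1]}-y^{[2\beta-1]}),
$$
which follows from Cauchy–Schwarz. ∎

### 5.2 A spectral criterion

Fix $0<s\le2$ and $s<t<n$. Put
$$
h=t-s,\qquad r=s-h,\qquad\beta=\frac{n-s}{n-t},\qquad\theta=\frac{\beta^2}{2\beta-1}.
$$
Then $r>-n$, $\ 2\beta-1=\frac{n-r}{n-t}$, and $\theta^{-1}=1-\frac{h^2}{(n-s)^2}$.

**Proposition 6.** *Assume $I(r,s)$. Suppose there are $\mu,\nu>0$ with $2\nu>\frac st\mu$ such that, in every degree $k\ge0$,*
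$$
\big[1+\theta(p_s-1)+\theta\nu\,p_sy_s\big]^2\le p_r\,p_t\,(1+\mu y_t). \tag{5}
$$
*Then $I(s,t)$ holds, with equality exactly for $t$-bubbles.*

*Proof.* For smooth $f\ne0$ put $\psi=f^{[\beta]}\in C^1\subset H_s$, and
$$
R(f)=\frac{E_t(f)}{E_s(\psi)^{1/\beta}},\qquad X=\frac{F_s(\psi)}{E_s(\psi)},\qquad Y=\frac{F_t(f)}{E_t(f)} .
$$
Then $X,Y\in[0,1]$. The quotient $R$ is Möbius invariant, and $R(1)=1$.

*A lower bound for $R$.* Let $\chi=f^{[2\beta-1]}$, so that $\langle\chi,f\rangle=\langle\psi,\psi\rangle$. By Lemma 5, (5) and Cauchy–Schwarz,
$$
E_s(\psi)+\nu F_s(\psi)\le\big\langle\chi,[1+\theta(A_s-1)+\theta\nu D_s]f\big\rangle\le E_r(\chi)^{1/2}\big(E_t(f)+\mu F_t(f)\big)^{1/2}.
$$
Applying $I(r,s)$ to $\psi$ gives $E_r(\chi)\le E_s(\psi)^{2-1/\beta}$. Therefore
$$
R(f)\ge\frac{(1+\nu X)^2}{1+\mu Y}. \tag{6}
$$
In particular, $R_*=\inf R$ is positive.

*Normalization.* For $|z|<1$, consider the Möbius transformation
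$$
\Phi_z(\xi)=z+\frac{(1-|z|^2)(\xi+z)}{|\xi+z|^2}.
$$
By dominated convergence, the map $z\mapsto E_t(f)^{-1}\int\Phi_z\,fA_tf\,d\xi$ extends continuously to the closed ball and is the identity on the boundary. By Brouwer degree it has a zero $z$. This argument needs no sign condition on $fA_tf$. By (F1), replacing $f$ by $\pi_t(\Phi_z^{-1})f$ achieves
$$
\langle\xi_if,A_tf\rangle=0\qquad(i=1,\dots,n+1). \tag{7}
$$

*Second variation.* Assume (7). For $|\varepsilon|\le\frac12$ set
$$
G_i(\varepsilon)=\log R\big((1+\varepsilon\xi_i)f\big),\qquad m_i=\frac{\langle\xi_i\psi,A_s\psi\rangle}{E_s(\psi)} .
$$
This variation replaces $\psi$ by $(1+\varepsilon\xi_i)^\beta\psi$. Taylor expansion gives $G_i'(0)=-2m_i$ and
$$
\tfrac12G_i''(0)=\frac{E_t(\xi_if)}{E_t(f)}-\beta\frac{E_s(\xi_i\psi)}{E_s(\psi)}-(\beta-1)\frac{\langle\xi_i^2\psi,A_s\psi\rangle}{E_s(\psi)}+2\beta m_i^2 .
$$
Summing over $i$ and using Lemma 4,
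$$
\tfrac12\sum_iG_i''(0)=\frac{2(sX-tY)}{n-t}+2\beta\sum_im_i^2 . \tag{8}
$$

Multiplication by $1+\varepsilon\xi_i$ on $H_t$, and by $(1+\varepsilon\xi_i)^\beta$ on $H_s$, are smooth families of bounded invertible operators. Hence $|G_i''|$ and $|G_i'''|$ are bounded on $[-\frac12,\frac12]$ by a constant independent of $f$.

Let $\delta=\log(R(f)/R_*)$. Then $G_i(\pm\varepsilon)\ge G_i(0)-\delta$, so for $0<\varepsilon\le\frac12$,
$$
|G_i'(0)|\le\delta/\varepsilon+C\varepsilon,\qquad G_i''(0)\ge-2\delta/\varepsilon^2-C\varepsilon .
$$
Along any minimizing sequence satisfying (7), we therefore have $m_i\to0$ and $\liminf G_i''(0)\ge0$. By (8),
$$
Y\le\tfrac stX+o(1).
$$
Pass to a subsequence along which $X\to X_*$. Then (6) gives
$$
1\ge R_*\ge\frac{(1+\nu X_*)^2}{1+\frac st\mu X_*}.
$$
Since $2\nu>\frac st\mu$, this forces $X_*=0$ and $R_*=1$. Thus $I(s,t)$ holds.

If $R(f)=1$, normalize $f$ by (7) and apply the same argument to the constant sequence. It gives $X=0$, so the normalized $f$ is constant. The converse follows from Möbius invariance. ∎

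### 5.3 Verifying the criterion

**Case 1: $0<s<t\le2$.** Put
$$
\kappa=\max(1,\gamma_t/\gamma_s),\qquad\rho=\kappa s/t .
$$
We first show that $1-\rho\ge\sqrt2\,h/(n-s)$.

If $\kappa=1$, then $1-\rho=h/t\ge h/2$, while $n-s>3$. If $\kappa>1$, then $s<1$, so $n-s>4$, and
$$
1-\rho=\frac{h\,(n(n-2)+st)}{4t\gamma_s}\ge\frac h2\cdot\frac{n(n-2)}{(n-1)^2}\ge\frac{15}{32}h .
$$
The claim follows in both cases. Thus $0<\rho<1$ and
$$
\theta^{-2}>1-\frac{2h^2}{(n-s)^2}\ge1-(1-\rho)^2=\rho(2-\rho). \tag{9}
$$

Choose
$$
\nu=\frac1{\theta^2\rho}-1,\qquad a=\theta(1+\nu),\qquad\mu=\kappa(a^2-1).
$$
By (9), $\nu>0$. Hence $a>1$ and $\mu>0$. Also by (9),
$$
2\nu-\frac st\mu=\frac{\theta^{-2}-\rho(2-\rho)}\rho>0 .
$$

To prove (5), we use three facts:

* $p_s-1\le p_s-p_{s-2}=p_sy_s$, because $p_{s-2}\le1$;
* $y_s\le\kappa y_t$;
* $p_s^2\le p_rp_t$, because $\frac{(N+s)^2}{(N-s)^2}\le\frac{(N+s)^2-h^2}{(N-s)^2-h^2}$ for $N\ge n$.

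Since $0\le y_s\le1$, the left side of (5) is at most
$$
p_s^2\big(1+(a-1)y_s\big)^2\le p_s^2\big(1+(a^2-1)y_s\big)\le p_rp_t(1+\mu y_t).
$$
So Proposition 6 shows that $I(s-h,s)$ implies $I(s,s+h)$. Since $I(s-h,s)$ is known when $s\le h$, induction on $\lceil s/h\rceil$ with $h$ fixed proves Theorem 3(i) in Case 1.

**Case 2: $s=2$ and $2<t\le n-\frac32$.** Here $r=4-t$, and $I(r,2)$ holds by (F3) or Case 1.

The left side of (5) equals $(1+\theta(1+\nu)\lambda/\gamma_2)^2$. By (4) and $p_r=1/p_{t-4}$, the right side equals
$$
\Big(1+\frac{(1+\mu)\lambda}{\gamma_t}\Big)\Big(1+\frac\lambda{\gamma_{t-2}}\Big)\ \ge\ \Big(1+\lambda\sqrt{\frac{1+\mu}{\gamma_t\gamma_{t-2}}}\Big)^2 .
$$
Thus (5) holds whenever $1+\nu=\tau\sqrt{1+\mu}$, where $\tau>0$ is defined by
$$
\tau^2=\frac{\gamma_2^2}{\theta^2\gamma_t\gamma_{t-2}}=1-\frac{4(n-1)h^2}{(n-2)^2(n^2-h^2)} .
$$
Since $n\ge5$ and $h=t-2\le n-\frac72$,
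$$
\frac{t^2}{(n-2)^2}\le\frac{49}{36}<\frac{91}{64}\le\frac{7n-49/4}{4(n-1)}\le\frac{n^2-h^2}{4(n-1)} .
$$
With $\rho=2/t\in(0,1)$, this says $\tau^2>1-h^2/t^2=\rho(2-\rho)$.

Choose $\nu=\tau^2/\rho-1$ and $\mu=\tau^2/\rho^2-1$. Both are positive, $1+\nu=\tau\sqrt{1+\mu}$, and
$$
2\nu-\rho\mu=\frac{\tau^2-\rho(2-\rho)}\rho>0 .
$$
So Proposition 6 applies.

**Case 3: $s=2$ and $n-\frac32<t<n$.** Choose an integer $j\ge2$ with $\frac32\le j(n-t)<3$, and put $t'=n-j(n-t)$. Then $2<t'\le n-\frac32$. Case 2, applied to $f^j$, and Theorem 3(ii) give
$$
E_2(f^{[\beta]})=E_2\big((f^j)^{[\beta/j]}\big)\le E_{t'}(f^j)^{\beta/j}\le E_t(f)^\beta .
$$
The first equality uses $E_2(|u|)=E_2(u)$. Equality throughout forces equality in Theorem 3(ii), so $f$ is a bubble.

**Case 4: $0<s<2<t<n$.** Combine $I(s,2)$ and $I(2,t)$. Equality forces equality in $I(2,t)$, so $f$ is a bubble.

In all cases, bubbles give equality by (F1). This completes the proof of Theorem 3. ∎

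## 6. Proof of Theorem 1

We first rederive the energy identity of [1]. Expand $f=\sum f_k$, and regard each $f_k$ as a homogeneous harmonic polynomial of degree $k$. Put $\ell_k=k+\frac{d-2}2$ and
$$
v_0(x)=\sum_k\Big(1+\frac{\ell_k-1}2(1-|x|^2)\Big)f_k(x).
$$
The series converges in $C^\infty(\overline B)$. The function $v_0$ is biharmonic, has trace $f$, and satisfies (N). Moreover $\Delta v_0=-2\sum_k(\ell_k^2-1)f_k$, so
$$
\int_B(\Delta v_0)^2dx=2\sum_k(\ell_k^2-1)(\ell_k-1)\oint f_k^2\,d\sigma .
$$

We have $2(\ell_k^2-1)=2\lambda_k+b_d$, and $P_3$ has eigenvalues $\ell_k(\ell_k^2-1)$. Hence $\mathcal E(v_0)=2|S^n|\langle f,P_3f\rangle$. Both $v-v_0$ and its normal derivative vanish on $S^n$, so Green's formula gives $\int_B\Delta v_0\,\Delta(v-v_0)\,dx=0$. Therefore
$$
\mathcal E(v)=2|S^n|\,\langle f,P_3f\rangle+\int_B\big(\Delta(v-v_0)\big)^2dx. \tag{10}
$$
The last term vanishes exactly when $v$ is biharmonic.

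**Dimensions $d\ge5$.** Here $2P_3=c_dA_3$. For $(s,t)=(2,3)$ we have $\beta=\frac{d-3}{d-4}$. Since $A_2=1-\frac4{n(n-2)}\Delta$,
$$
E_2(f^{[\beta]})=E_2(|f|^\beta)=\int|f|^{\frac2{d-4}}\Big(f^2+\frac{4(d-3)}{(d-1)(d-4)^2}|\nabla f|^2\Big)d\xi .
$$
This is at most $E_3(f)^\beta$. For $d\ge6$ that follows from Theorem 3(i). For $d=5$ we have $\beta=2$, and it follows from Theorem 3(ii). Together with (10), this proves (A′).

**Dimension $d=4$.** Theorem 3(iii) with $n=3$ and $s=2$, followed by (10) and $|S^3|=2\pi^2$, gives
$$
\log\int e^{f-\bar f}\Big(1+\frac13|\nabla f|^2\Big)d\xi\le\frac14\langle f,P_3f\rangle\le\frac{\mathcal E(v)}{16\pi^2}.
$$
This is (B′).

In every dimension, the equality cases follow from (10) and those of Theorem 3. ∎
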